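\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title[No free subgroups and no invariant measures]{Groups of
homeomorphisms without free subgroups or invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a closed connected smooth manifold of dimension at least
three and Euler characteristic zero. We construct a finitely generated
group of homeomorphisms of $M$ that contains no noncyclic free group and
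preserves no probability measure. Thus Margulis's alternative for
homeomorphisms of the circle fails in every dimension greater than two.
\end{abstract}

\maketitle

\section*{Introduction}

Answering a question of Ghys, Margulis \cite{Margulis} proved that a
group of homeomorphisms of the circle preserves a probability measure or
contains a noncyclic free group; see also \cite{Ghys}. This substitute
for the Tits alternative suggests two statements about an arbitrary
closed manifold $M$. The first is a conjecture of Ghys, recorded in
\cite[Section~4]{Fisher}:
\begin{enumerate}
\item[(D)] A finitely generated group of diffeomorphisms of $M$
preserves a Borel probability measure or contains a noncyclic free
group.
\end{enumerate}
The second asks for no regularity, like the theorem of Margulis:
\begin{enumerate}
\item[(H)] A finitely generated group of homeomorphisms of $M$ preserves
a Borel probability measure or contains a noncyclic free group.
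\end{enumerate}
Alternatives of this kind are known for dendrites \cite{DuchesneMonod}
and for certain actions on compact subsets of the line
\cite{HurtadoMiliton}, \cite{MalicetMiliton}. A counterexample has to be
a nonamenable group without noncyclic free subgroups. Such groups exist
\cite{Olshanskii}, even among groups of homeomorphisms of the circle
\cite{Monod}, \cite{LodhaMoore}, but the latter examples fix a point. To
our knowledge, (H) had not been decided for any closed manifold of
dimension greater than one.

\medskip

We show that (H) is false. By Theorem~\ref{theo:main}, it fails for
every closed connected smooth manifold of dimension at least three with
$\chi(M)=0$. These include all closed $3$-manifolds, the tori of
dimension at least three and the spheres $S^3,S^5,S^7,\dotsc$. The
groups we construct move points along the orbits of a flow, piecewise
affinely on each orbit. Any two of their elements have a common fixed
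point, although the whole group has no invariant measure. The actions
are not smooth, and we do not settle (D). Nor do we settle (H) for
surfaces or when $\chi(M)\neq0$.

\medskip

Our way of excluding free subgroups resembles S\'anchez's way of
finding free objects in Malcev-Neumann skew fields \cite{Sanchez}. He
sorts ordered groups into three types, according to whether conjugation
acts trivially on the convex jumps, acts on one of them by a homothety,
or displaces a convex subgroup. We apply a similar sorting to the convex
hulls of the orbits of two piecewise affine maps of a nonarchimedean
ordered field, and obtain a relation in each case. Over the reals this
is the argument of Brin and Squier \cite{BrinSquier}. The nonarchimedean
version gives one relation for all pairs with a given number of
breakpoints.

To use that relation we need common fixed points. Hyde and Lodha
\cite[Section~5]{HydeLodha} showed that every element of their simple
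groups has a fixed point, by means of a mirror symmetry and the
intermediate value theorem. Mirror symmetries also underlie the periodic
groups of Nekrashevych \cite{Nekrashevych}. We let the action depend on
a point of a sphere and use the Borsuk--Ulam theorem, which treats
several elements at once. Groups that act piecewise linearly along a
flow were studied by Matte Bon and Triestino \cite{MatteBonTriestino}.

Section~\ref{sec:prelim} fixes the notation and lists the results from
topology that we need. In Section~\ref{sec:technical} we prove the
uniform relation and deduce a criterion for a group acting along a flow
to violate (H).

Section~\ref{sec:main} contains the construction. We first work on the
line. Then we build a flow on $M$ with the plugs of Wilson \cite{Wilson}
and Schweitzer \cite{Schweitzer}, and blow up some of its orbits, in the
spirit of Denjoy \cite{Denjoy} and Rees \cite{Rees}, so that the
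parameter in the sphere becomes a continuous function on $M$.

Section~\ref{sec:consequences} collects some consequences. One of them
is that every noncommutative subgroup of our groups still contains a
free monoid on two generators.

\section{Preliminaries}\label{sec:prelim}

Groups act on the left. The \emph{support} of a bijection is the set of
points that it moves, and $H''$ is the second derived subgroup of a
group $H$.

\subsection{Ordered fields and free groups}

Let $\F$ be an ordered field. An increasing bijection of $\F$ is
\emph{piecewise affine with at most $m$ breakpoints} if there is a set
$B\subseteq\F$ with at most $m$ elements such that the bijection agrees
with an affine map on each of the open intervals into which $B$ divides
$\F$. The group of invertible affine maps of $\F$ is metabelian.

A free group contains no copy of $\Z^2$. Hence, in a noncyclic free
group $H$, finitely many nontrivial normal subgroups have nontrivial
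intersection. Moreover $H''\neq1$.

\subsection{Groups acting along a flow}\label{sec:flows}

Let $\psi$ be a continuous flow on a compact metrizable space $X$. We
call a continuous function $\delta\colon X\to\R$ \emph{admissible} if
there is an integer $m$ such that, for every $p\in X$, the function
$s\mapsto\delta(\psi_sp)$ is piecewise affine, has slopes in
$[-\frac12,\frac12]$ and has at most $m$ breakpoints in each interval of
length one. Then
$$g_\delta(p)=\psi_{\delta(p)}(p)$$
is continuous and permutes each orbit, so it is a homeomorphism of $X$.
The maps $g_{r\delta}$, $0\leq r\leq1$, form an isotopy from the
identity to $g_\delta$.

Let $\{\delta_c\}_{c\in S}$ be a finite family of admissible functions,
and let $F$ be the free group on $S$. We obtain a morphism
$F\to\Homeo(X)$, $u\mapsto g_u$, with $g_c=g_{\delta_c}$. For each
$p\in X$ we also obtain an action $\rho_p$ of $F$ on $\R$ by increasing
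homeomorphisms, given by
$$\rho_p(c)(s)=s+\delta_c(\psi_sp),\qquad c\in S.$$
For all $u\in F$ and $r,s\in\R$,
\begin{equation}\label{eq:orbit}
g_u(\psi_sp)=\psi_{\rho_p(u)(s)}(p),\qquad
\rho_{\psi_rp}(u)(s)=\rho_p(u)(s+r)-r.
\end{equation}

We say that $p$ is a \emph{barrier} for $u_1,\dotsc,u_d\in F$ if
$\rho_p(u_j)(0)=0$ for all $j$. By \eqref{eq:orbit}, a barrier is fixed
by every $g_{u_j}$. Also, $s$ is a common fixed point of the maps
$\rho_p(u_j)$ if and only if $\psi_sp$ is a barrier.

\subsection{Results from topology}\label{sec:topology}

We use the following classical facts.
\begin{enumerate}[\rm(T1)]
\item (Borsuk--Ulam \cite{Matousek}.) Every continuous odd map
$S^d\to\R^d$ has a zero.

\item (Hopf; Wilson \cite{Wilson}.) Let $M$ be a closed connected smooth
$n$-manifold with $\chi(M)=0$. Then $M$ has a smooth vector field $V$
without zeros. There are finitely many pairwise disjoint flow boxes
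$D\times[0,1]$ for $V$, where $D$ is a closed $(n-1)$-disc, and a
smaller concentric closed disc $D'$, such that every forward orbit of
$V$ meets one of the sets $D'\times\{0\}$.

\item (Denjoy \cite{Denjoy}; see also \cite{Schweitzer}.) Let $\alpha$
be irrational. Suspend, with return time $2$, a $C^1$ Denjoy
diffeomorphism with rotation number $2\alpha$ and one orbit of gaps.
This gives a $C^1$ vector field $v$ on the $2$-torus $\T$, with flow
$\varphi$, and a continuous surjection
$(y,h)\colon\T\to\R/\Z\times\R/2\Z$ such that
$$y(\varphi_sx)=y(x)+s\alpha,\qquad h(\varphi_sx)=h(x)+s.$$
The flow has a unique minimal set $\Lambda$. Its complement is the
disjoint union of the arcs $\varphi_s(I)$, $s\in\R$, for an open arc
$I\subseteq h^{-1}(0)$. These arcs accumulate only on $\Lambda$ as
$|s|\to\infty$. The nontrivial fibres of $(y,h)$ are the arcs
$\varphi_s(\bar I)$.

\item (Nachbin \cite{Nachbin}.) Let $\leq$ be a partial order with
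closed graph on a compact Hausdorff space $Y$. If $q\nleq p$, there is a
continuous order-preserving map $f\colon Y\to[0,1]$ with $f(p)<f(q)$.
\end{enumerate}

If $Y$ is metrizable in (T4), countably many maps $f_j$ serve for all
pairs $(p,q)$. Then $\sum_j2^{-j}f_j$ is continuous and strictly
increasing.

\section{Technical results}\label{sec:technical}

For $\F=\R$ the first lemma is due to Brin and Squier
\cite{BrinSquier}. A general ordered field is not complete, so orbits
need not accumulate at fixed points. We work instead with convex sets,
which we sort into three types; compare \cite[Section~3]{Sanchez}.

\begin{lem}\label{lem:field}
Let $\F$ be an ordered field, and let $f,g$ be increasing piecewise
affine bijections of $\F$ with finitely many breakpoints. Then $\{f,g\}$
is not a basis of a free group of rank two.
\end{lem}

\begin{proof}
Suppose that $H=\langle f,g\rangle$ is free of rank two, and let $B$ be
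the set of breakpoints of $f$ and $g$. Consider the convex hulls of the
orbits of $H$. If $t'$ lies between two points of $Ht$, then $t$ lies
between two points of $Ht'$. Hence these hulls form a partition of $\F$
into $H$-invariant convex sets, and each of them is the hull of the
orbit of any of its points. Every hull $C$ is of one of the following
types.
\begin{enumerate}[Type 1:]
\item $C$ is a single point.
\item $C$ is not a single point and $C\cap B=\emptyset$.
\item $C$ is not a single point and $C\cap B\neq\emptyset$.
\end{enumerate}

On a hull of type~1 the group $H$ acts trivially. On a hull of type~2 it
acts by affine maps, so $H''$ acts trivially.

Let $C$ be of type~3. It has no greatest or least element, because such
an element would be fixed by $H$. As $B$ is finite, $f$ and $g$ agree
with affine maps $f_0$ and $g_0$ on some nonempty final segment of $C$.
The elements of $H$ map final segments of $C$ onto final segments.
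Therefore, for every word $u$, the maps $u(f,g)$ and $u(f_0,g_0)$ agree
on a nonempty final segment of $C$. It follows that each $e\in H''$ is
the identity on a nonempty final segment of $C$, and likewise on a
nonempty initial segment.

Take $1\neq e\in H''$. The support of $e$ in $C$ lies in an interval
$[a,b]$ with $a,b\in C$. Since $C$ is the hull of $Ha$ and has no
greatest element, there is $k\in H$ with $k(a)>b$. Then $e$ and
$kek^{-1}$ have disjoint supports in $C$. If $H$ acted faithfully on
$C$, they would generate a copy of $\Z^2$. So the kernel $N_C$ of the
action on $C$ is nontrivial.

There are finitely many hulls of type~3. The intersection of $H''$ with
the corresponding subgroups $N_C$ is thus nontrivial. But it acts
trivially on $\F$, a contradiction.
\end{proof}

The reason for allowing every ordered field is that the relation can
then be chosen uniformly.

\begin{lem}\label{lem:uniform}
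For each $m$ there is a nontrivial word $w_m$ in the free group of rank
two with the following property. If $f,g$ are increasing piecewise
affine bijections of $\R$ with at most $m$ breakpoints each, then
$w_m(f,g)=1$.
\end{lem}

\begin{proof}
Suppose that the statement fails for some $m$. Enumerate the nontrivial
words as $u_1,u_2,\dotsc$. For each $j$, choose a nontrivial word that
lies in the normal closure of each of $u_1,\dotsc,u_j$. Choose a pair
$(f_j,g_j)$, with at most $m$ breakpoints each, that does not satisfy
this word. Then $u_i(f_j,g_j)\neq1$ whenever $i\leq j$.

Let $\F$ be the ultrapower of $\R$ by a nonprincipal ultrafilter on the
set of indices $j$. It is an ordered field. The sequences $(f_j)$ and
$(g_j)$ define increasing piecewise affine bijections $f,g$ of $\F$ with
at most $m$ breakpoints each. Moreover $u_i(f,g)\neq1$ for every $i$.
This contradicts Lemma~\ref{lem:field}.
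\end{proof}

We can now state the criterion. The notation is that of
Section~\ref{sec:flows}.

\begin{prop}\label{prop:criterion}
Let $\{\delta_c\}_{c\in S}$ be a finite family of admissible functions
on $X$. Suppose that
\begin{enumerate}[\rm(1)]
\item the functions $\delta_c$ have no common zero, and
\item for all $u_1,u_2\in F$ there is $T>0$ such that every orbit
segment of length $T$ contains a barrier for $u_1,u_2$.
\end{enumerate}
Then $G=\langle g_c\mid c\in S\rangle$ contains no noncyclic free group
and preserves no Borel probability measure on $X$.
\end{prop}

\begin{proof}
Fix $u_1,u_2\in F$, and let $T$ be as in (2). For each $p\in X$, the
line is a union of compact intervals of length at most $2T+1$ whose
endpoints are fixed by $\rho_p(u_1)$ and $\rho_p(u_2)$. The functions
$\delta_c$ are bounded and admissible. Hence the number of breakpoints
of $\rho_p(u_1)$ and $\rho_p(u_2)$ in such an interval has a bound that
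depends neither on $p$ nor on the interval. Restrict both maps to one of
the intervals and extend them by the identity. Lemma~\ref{lem:uniform}
gives a nontrivial word $w$, the same for all $p$ and all intervals,
that these extensions satisfy. Thus $w(\rho_p(u_1),\rho_p(u_2))=1$ for
every $p$. By \eqref{eq:orbit}, $w(g_{u_1},g_{u_2})=1$. So $G$ has no
free subgroup of rank two.

Suppose that $\mu$ is a $G$-invariant probability measure, and let
$c\in S$. By (2), $\rho_p(c)$ has fixed points on both sides of $0$. The
monotone sequence $s_j=\rho_p(c)^j(0)$ therefore converges, and
$\delta_c(g_c^jp)=s_{j+1}-s_j$ tends to zero for every $p$. By
invariance and dominated convergence,
$$\int|\delta_c|\,d\mu=\lim_{j\to\infty}\int|\delta_c\circ g_c^j|\,d\mu=0.$$
Hence $\mu$ is concentrated on the common zeros of the functions
$\delta_c$, contrary to (1).
\end{proof}

\section{Main result}\label{sec:main}

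\begin{theo}\label{theo:main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq3$ with
$\chi(M)=0$, and let $d\geq2$. There is a finitely generated group $G$
of homeomorphisms of $M$, all isotopic to the identity, such that
\begin{enumerate}[\rm(1)]
\item $G$ contains no noncyclic free group,
\item $G$ preserves no Borel probability measure on $M$, and
\item any $d$ elements of $G$ have a common fixed point.
\end{enumerate}
\end{theo}

We fix $M$ and $d$, and prove the theorem in four steps.

\subsection{Actions on the line}\label{sec:line}

Let $F_0$ be the free group on $\{a_0,\dotsc,a_d,b\}$, and set
$$\tau(s)=\max\Bigl\{0,\frac14-\frac{|s|}2\Bigr\}.$$
Let $\omega=(\omega_k)_{k\in\Z}$ be a sequence of points
$\omega_k=(\omega_{k,0},\dotsc,\omega_{k,d})$ of the unit sphere $S^d$.
We define an action $\rho_\omega$ of $F_0$ on $\R$ by
\begin{equation}\label{eq:generators}
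\begin{aligned}
\rho_\omega(a_i)(s)&=s+\sum_{k\in\Z}\omega_{k,i}\,\tau(s-k),\\
\rho_\omega(b)(s)&=s+\sum_{k\in\Z}(-1)^k\,\tau\bigl(s-k-\tfrac12\bigr).
\end{aligned}
\end{equation}
The generators move points by at most $\frac14$. Each $\rho_\omega(a_i)$
preserves $[k-\frac12,k+\frac12]$, and its restriction to this interval
depends only on $\omega_k$. So, if $u$ has length at most $\ell$, then
$\rho_\omega(u)(0)$ is a continuous function of
$\omega_{-\ell},\dotsc,\omega_\ell$ alone.

Put $\omega^*_k=-\omega_{-k}$. Since $\tau$ is even,
\eqref{eq:generators} gives
\begin{equation}\label{eq:mirror}
\rho_{\omega^*}(u)(-s)=-\rho_\omega(u)(s)
\end{equation}
for each generator $u$, and hence for every $u\in F_0$.

\begin{lem}\label{lem:borsuk}
Let $u_1,\dotsc,u_d\in F_0$ have length at most $\ell$, and let
$\sigma_1,\dotsc,\sigma_\ell\in S^d$. There is $\sigma_0\in S^d$ such
that $0$ is fixed by $\rho_\omega(u_1),\dotsc,\rho_\omega(u_d)$ whenever
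\begin{equation}\label{eq:window}
(\omega_{-\ell},\dotsc,\omega_\ell)=
(-\sigma_\ell,\dotsc,-\sigma_1,\sigma_0,\sigma_1,\dotsc,\sigma_\ell).
\end{equation}
\end{lem}

\begin{proof}
For $\sigma_0\in S^d$ and $\omega$ as in \eqref{eq:window}, the vector
$(\rho_\omega(u_j)(0))_{j=1}^d$ is a continuous function of $\sigma_0$.
Passing from $\omega$ to $\omega^*$ changes the sign of $\sigma_0$ and
keeps the other entries of \eqref{eq:window}. By \eqref{eq:mirror} this
function is odd, and (T1) applies.
\end{proof}

We call $\sigma_0$ a \emph{solution} for the data
$(\ell;u_1,\dotsc,u_d;\sigma_1,\dotsc,\sigma_\ell)$. Next we make
solutions occur along an irrational rotation. For
$y\in\R/\Z\setminus\{0,\frac12\}$ set
$$\xi(y)=\frac{\sgn(\sin2\pi y)}3\Bigl(2+\sin\frac1{|\sin2\pi y|}\Bigr).$$
The function $\xi$ is odd, continuous and constant on no interval. Its
values lie in $E=[-1,-\frac13]\cup[\frac13,1]$, and it takes each of
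them in every punctured neighbourhood of $0$.

\begin{lem}\label{lem:rotation}
There exist an irrational number $\alpha$, a continuous map
$\Theta\colon[-1,1]\to S^d$ and an open set $O\subseteq(-1,1)$, on which
$\Theta$ is locally constant, with the following property. Given
$u_1,\dotsc,u_d\in F_0$ of length at most $\ell$, there are a nonempty
open set $Y\subseteq\R/\Z$ and a sequence $\omega$ in $S^d$ such that
\begin{enumerate}[\rm(1)]
\item $\rho_\omega(u_j)(0)=0$ for $j=1,\dotsc,d$, and
\item for all $y\in Y$ and $|k|\leq\ell$, the number $\xi(y+k\alpha)$ is
defined, belongs to $O$, and is mapped to $\omega_k$ by $\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P\colon[0,1]\to S^d$ be a continuous map with $P((0,1))=S^d$. Let
$N_0$ be the set of rationals in $(0,1)$. Given a countable set $N_j$,
there are countably many data whose points $\sigma_k$ belong to
$\pm P(N_j)$. For each of them, add to $N_j$ a point of $(0,1)$ that $P$
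maps to a solution. This defines $N_{j+1}$. Put $N=\bigcup_jN_j$ and
$Q=P(N)\cup-P(N)$. Then all data with points in $Q$ have a solution in
$Q$.

Choose a continuous nondecreasing surjection
$\kappa\colon[\frac13,1]\to[0,1]$ such that the fibres over the points
of $N$ are nondegenerate intervals of total length $\frac23$. One may
take the generalized inverse of an increasing jump function with jumps
at the points of $N$. Set $\Theta=P\circ\kappa$ on $[\frac13,1]$ and
$\Theta(s)=-\Theta(-s)$ on $[-1,-\frac13]$. Extend $\Theta$ to
$[-\frac13,\frac13]$ by any path in $S^d$. Let $O$ be the union of the
interiors of those fibres and of their negatives. Then $O$ is dense in
$E$, the map $\Theta$ is locally constant on $O$, and $\Theta(O)=Q$.

The set $\xi^{-1}(O)$ is open and dense in $\R/\Z$. By the Baire
category theorem, there is an irrational $\alpha$ such that
$k\alpha\in\xi^{-1}(O)$ for every integer $k\neq0$.

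Now let $u_1,\dotsc,u_d$ and $\ell$ be given. For $k\neq0$ put
$\omega_k=\Theta(\xi(k\alpha))\in Q$. Then $\omega_{-k}=-\omega_k$. Let
$\omega_0\in Q$ be a solution for
$(\ell;u_1,\dotsc,u_d;\omega_1,\dotsc,\omega_\ell)$, so that (1) holds.
The conditions in (2) define an open set $Y$. Those with $k\neq0$ hold
for all $y$ near $0$. The one with $k=0$ holds for some $y$ arbitrarily
near $0$, because $\omega_0\in\Theta(O)$. So $Y$ is not empty.
\end{proof}

We fix $\alpha$, $\Theta$ and $O$ as in Lemma~\ref{lem:rotation}, and
take the Denjoy flow of (T3) for this $\alpha$. The nontrivial fibres of
$(y,h)$ lie over a single orbit of the linear flow. After adding a
constant to $y$, we may therefore assume that
\begin{equation}\label{eq:fourpoints}
\{x\in\T\mid y(x)\in\{0,\tfrac12\},\ h(x)\in\{0,1\}\}
\text{ consists of four points of }\Lambda.
\end{equation}

\subsection{A flow on the manifold}\label{sec:plug}

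Write $\Delta_r=[-r,r]^{n-3}$, which is a point if $n=3$. The following
construction is Schweitzer's plug \cite{Schweitzer}, modified so that it
traps an open set of orbits.

\begin{lem}\label{lem:plug}
There exist a $C^1$ vector field without zeros on $M$, with flow $\psi$,
and a compact neighbourhood $W_1$ of $\Lambda$ in $\T$, such that the
following hold.
\begin{enumerate}[\rm(1)]
\item $M$ contains a finite disjoint union $R$ of copies of
$W_1\times\Delta_2\times[-\frac12,\frac12]$, with coordinates $(x,w,z)$.
On each copy the vector field is $\varepsilon v+\beta\,\partial_z$,
where $\varepsilon=\pm1$ is constant and $\beta$ is a smooth function.
\item Let $K\subseteq R$ be the union of the copies of
$\Lambda\times\Delta_1\times\{0\}$. Then $\beta=0$ on $K$, and the limit
set of every forward orbit of $\psi$ is contained in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
With the notation of (T3), set
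$A=\Lambda\cup\bigcup_{s\geq0}\varphi_s(\bar I)$. This is a compact
proper subset of $\T$ with nonempty interior, and it is forward
invariant. Every full orbit contained in $A$ lies in $\Lambda$. Let $W$
be the complement in $\T$ of an open disc whose closure misses $A$. Let
$W_1$ be a compact neighbourhood of $A$ in the interior of $W$.

On $\Pi=W\times\Delta_3\times[-2,2]$ consider the vector field
$\gamma v+\beta\,\partial_z$, where $\beta$ and $\gamma$ are smooth
functions such that
\begin{enumerate}[$-$]
\item $\beta$ is even in $z$, is nonnegative, and vanishes exactly on
$A\times\Delta_1\times\{\pm1\}$;
\item $\gamma$ is odd in $z$, is nonnegative for $z\leq0$, and equals
$1$ on $W_1\times\Delta_2\times[-\frac32,-\frac12]$;
\item $\beta=1$ and $\gamma=0$ near $\partial\Pi$.
\end{enumerate}
This field has no zeros. We record three properties of its orbits.

(a) The reflection $z\mapsto-z$ takes the field to its negative. Hence
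an orbit that enters at $(x,w,-2)$ and later leaves $\Pi$ does so at
$(x,w,2)$.

(b) An orbit that enters at a point of $A\times\Delta_1\times\{-2\}$
never leaves. Indeed, while $z\leq0$ its first coordinate $x(s)$ moves
forward along $\varphi$, and so stays in $A$. During this time the
constant $-1$ solves the equation $\dot z=\beta(x(s),w,z)$. By
uniqueness, the orbit does not reach the level $z=-1$.

(c) If a forward orbit stays in $\Pi$, then $z$ is nondecreasing along
it. Thus $z$ is constant on its limit set, and $\beta$ vanishes there.
The limit set is invariant and contained in
$A\times\Delta_1\times\{\pm1\}$. So it lies in
$\Lambda\times\Delta_1\times\{\pm1\}$.

The surface $W$ is a disc with two bands. Immerse it in the plane with
the bands crossing, and raise one band above the other. This embeds $W$
in $\R^3$ transversally to the vertical direction. Thickening it
vertically and multiplying by $\Delta_3$, we embed $\Pi$ in the interior
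of $D\times[0,1]$ so that the segments
$\{(x,w)\}\times[-2,2]$ become upward vertical segments. The projection
of $A\times\Delta_1\times\{-2\}$ to $D$ has nonempty interior. After
composing with a diffeomorphism of $D$, we may assume that it contains
the disc $D'$ of (T2).

Place such a copy of $\Pi$ in each flow box of (T2), and rescale $V$ so
that it equals $\partial_z$ on these copies. Replace $V$ on each of them
by $\gamma v+\beta\,\partial_z$. Let $\psi$ be the resulting flow.

Suppose that a forward orbit of $\psi$ does not eventually stay in one
copy of $\Pi$. By (a), from some time on it has the same entrance and
exit points as a forward orbit of $V$. By (T2) it then enters a copy of
$\Pi$ through $A\times\Delta_1\times\{-2\}$, which contradicts (b). So
(c) applies to every forward orbit. Finally, let $R$ be the union of the
sets $W_1\times\Delta_2\times[\pm1-\frac12,\pm1+\frac12]$, with the last
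coordinate recentred at $0$.
\end{proof}

On $K$ the flow is $\psi_s(x,w,0)=(\varphi_{\varepsilon s}x,w,0)$. In
particular $K$ is invariant and $\psi$ has no periodic orbit.

\subsection{Blowing up the singular orbits}\label{sec:blowup}

We regard $y$ and $h$ as functions on $R$. Set
$$\Gamma=\{p\in R\mid h(p)\in\{0,1\}\},\qquad
\Gamma'=\{p\in R\mid h(p)\in\{\tfrac12,\tfrac32\}\}.$$
Choose a continuous function $\lambda\colon M\to[0,1]$ that equals $1$
near $K$ and is supported on points whose orbit stays in the interior of
$R$ for all times in $[-1,1]$. Inside $R$ the function $h$ varies with
speed $\pm1$. So $\Gamma$ and $\Gamma'$ are transverse to the flow.
Moreover, two visits of an orbit to $\Gamma\cap\{\lambda>0\}$ are at
least one unit of time apart, and the same holds for $\Gamma'$.

The function $\xi\circ y$ is not continuous. We shall replace $M$ by a
homeomorphic space on which it has a continuous extension. For
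$p=(x,w,z)\in\Gamma$ and $y=y(x)$, put
$$f_1(p)=\xi(y)\,|\sin2\pi y|+z,\qquad
f_2(p)=|\sin2\pi y|+\dist(w,\Delta_1),$$
where the first product is $0$ if $y\in\{0,\frac12\}$. Both functions
are continuous. We call $p$ \emph{singular} if $f_1(p)=f_2(p)=0$. By
\eqref{eq:fourpoints}, the singular points lie in $K$. Since $\alpha$ is
irrational, no orbit contains two of them.

For a nonsingular $p\in\Gamma$, let $\zeta(p)$ be the point of $[-1,1]$
nearest to $f_1(p)/f_2(p)$. If $f_2(p)=0$, the quotient is read as
$\pm\infty$ according to the sign of $f_1(p)$. The function $\zeta$ is
continuous on the nonsingular points and nondecreasing in $z$. Moreover,
\begin{equation}\label{eq:zetaonK}
\zeta(p)=\xi(y(p))\quad\text{for every nonsingular }p\in\Gamma\cap K.
\end{equation}

Let $X$ be the set of pairs $(p,e)$, where $p\in M$ and $e\colon\R\to\R$
is a function of the form
\begin{equation}\label{eq:X}
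e(s)=\sum_{r\,:\,\psi_rp\in\Gamma}\lambda(\psi_rp)\,\zeta_r\,\tau(s-r).
\end{equation}
Here $\zeta_r=\zeta(\psi_rp)$ if $\psi_rp$ is nonsingular, and $\zeta_r$
is an arbitrary element of $[-1,1]$ if it is singular. We give $X$ the
topology induced by $M\times C(\R)$, with uniform convergence on compact
sets in $C(\R)$.

The functions $e$ are uniformly bounded and $\frac12$-Lipschitz. By the
transversality of $\Gamma$ and the continuity of $\lambda$ and $\zeta$,
a limit of pairs of the form \eqref{eq:X} is again of that form. Thus
$X$ is compact and metrizable. It carries the flow
$$\tilde\psi_r(p,e)=(\psi_rp,\,e(\cdot+r)),$$
and the projection $\pi\colon X\to M$ is equivariant.

The fibre $\pi^{-1}(p)$ is a single point unless the orbit of $p$
contains a singular point. In that case $p\in K$, and the fibre is an
arc parametrized by the free coefficient $\zeta_r\in[-1,1]$. On
$\pi^{-1}(\Gamma\cap\{\lambda>0\})$ the coefficient $\zeta_0$ equals
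$4e(0)/\lambda(p)$, so it is a continuous function. We denote it by
$\tilde\zeta$.

\begin{lem}\label{lem:manifold}
The space $X$ is homeomorphic to $M$.
\end{lem}

\begin{proof}
A \emph{vertical} is a segment $\{(x,w)\}\times[-\frac12,\frac12]$ in
$R$. Order the preimage of each vertical first by the coordinate $z$,
and then, inside each fibre of $\pi$, by the free coefficient. Declare
points over different verticals to be incomparable. This is a partial
order on $\pi^{-1}(R)$, and we claim that its graph is closed.

Let $\tilde p_j\leq\tilde q_j$ converge to $\tilde p$ and $\tilde q$.
The limits lie over one vertical, and
$z(\pi\tilde p)\leq z(\pi\tilde q)$. So we may assume that
$\pi\tilde p=\pi\tilde q=p$ and that $\psi_rp$ is singular for some $r$.
The orbit of $p$ lies in $K$, which is in the interior of $R$. Hence,
for large $j$, the orbits of $\pi\tilde p_j$ and $\pi\tilde q_j$ stay in
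$R$ for all times between $-|r|-1$ and $|r|+1$. By
Lemma~\ref{lem:plug}(1), during that time they remain on a common
vertical and keep their order on it. They cross $\Gamma$ at a common
time $r_j\to r$. Since $\zeta$ is nondecreasing in $z$,
$$\tilde\zeta(\tilde\psi_{r_j}\tilde p_j)\leq
\tilde\zeta(\tilde\psi_{r_j}\tilde q_j).$$
In the limit we get $\tilde p\leq\tilde q$, as claimed.

By (T4) there is a continuous strictly increasing function
$\eta\colon\pi^{-1}(R)\to\R$. The fibres of $\pi$ over the ends of the
verticals are single points. After an affine change of $\eta$ over each
vertical, depending continuously on the vertical, we may assume that
$\eta=z$ at both ends. Choose a continuous function
$\nu\colon W_1\times\Delta_2\to[0,1]$ that is positive on
$\Lambda\times\Delta_1$ and vanishes on the boundary of
$W_1\times\Delta_2$. Define $\Phi\colon X\to M$ by $\Phi=\pi$ outside
$\pi^{-1}(R)$, and by
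$$\Phi(\tilde p)=\bigl(x,\,w,\,(1-\nu(x,w))\,z+\nu(x,w)\,\eta(\tilde p)\bigr)
\quad\text{if }\pi\tilde p=(x,w,z)\in R.$$
The two formulas agree over $\partial R$, so $\Phi$ is continuous.

Over each vertical, $\Phi$ is strictly increasing: if $\nu(x,w)=0$, the
vertical misses $K$ and $\pi$ is injective over it. The preimage of a
vertical is connected, because $\pi$ is a closed surjection with
connected fibres. Hence $\Phi$ maps this preimage onto the whole
vertical. Outside $R$ the fibres of $\pi$ are points. Thus $\Phi$ is a
continuous bijection between compact metrizable spaces.
\end{proof}

\subsection{The generators}\label{sec:generators}

\noindent{\bf Proof of Theorem~\ref{theo:main}.}
By Lemma~\ref{lem:manifold}, it is enough to construct $G$ on $X$. Write
$\Theta=(\Theta_0,\dotsc,\Theta_d)$. For $\tilde p\in X$ and
$p=\pi\tilde p$, set
\begin{align*}
\delta_{a_i}(\tilde p)&=\sum_{r\,:\,\psi_rp\in\Gamma}
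\varepsilon\,\lambda(\psi_rp)\,
\Theta_i\bigl(\tilde\zeta(\tilde\psi_r\tilde p)\bigr)\,\tau(r),\\
\delta_b(\tilde p)&=\sum_{r\,:\,\psi_rp\in\Gamma'}
\varepsilon\,\lambda(\psi_rp)\,
\sin\bigl(\pi h(\psi_rp)\bigr)\,\tau(r).
\end{align*}
Here $\varepsilon$ is the sign of the component of $R$ that contains
$\psi_rp$, and terms with $\lambda(\psi_rp)=0$ are omitted. These
functions are continuous. Along an orbit, each is a sum of translates of
$\tau$ with disjoint supports and coefficients in $[-1,1]$. So they are
admissible.

They have no common zero over $K$. Indeed, let $p\in K$. If
$p\notin\Gamma$, then $\delta_b(\tilde p)\neq0$. If $p\in\Gamma$, then
$(\delta_{a_i}(\tilde p))_{i=0}^d$ is a vector of length $\frac14$.
Their common zeros therefore project to a compact subset of
$M\setminus K$.

Every point of this subset has a flow box $E_0\times[-\theta,\theta]$
that is disjoint from $K$, with the point at time $0$. Consider the
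function $f(q)\max\{0,\theta-|s|\}/2$ of
$(q,s)\in E_0\times[-\theta,\theta]$, where $f\colon E_0\to[0,1]$ is
continuous, has compact support in the interior of $E_0$ and is positive
at the given point. Extended by zero and composed with $\pi$, it is
admissible. By compactness we find finitely many admissible functions
$\delta_{c_1},\dotsc,\delta_{c_m}$ that vanish over a neighbourhood of
$K$ and such that the family indexed by
$$S=\{a_0,\dotsc,a_d,b,c_1,\dotsc,c_m\}$$
has no common zero. Let $F$ be the free group on $S$, and let
$G=\langle g_c\mid c\in S\rangle$.

We claim that for all $u_1,\dotsc,u_d\in F$ there is $T$ such that every
orbit segment of length $T$ in $X$ contains a barrier for
$u_1,\dotsc,u_d$. Let $\ell$ bound the lengths of these words, and let
$u\mapsto\bar u$ be the retraction $F\to F_0$ that kills
$c_1,\dotsc,c_m$. Take $Y$ and $\omega$ from Lemma~\ref{lem:rotation}
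for $\bar u_1,\dotsc,\bar u_d$ and $\ell$.

Let $p\in K$ satisfy $h(p)=0$ and $y(p)\in Y$. For $|k|\leq\ell$, the
point $\psi_{\varepsilon k}p$ is a nonsingular point of $\Gamma$. By
\eqref{eq:zetaonK}, the value of $\zeta$ at it is $\xi(y(p)+k\alpha)$.
This value belongs to $O$, and $\Theta$ maps it to $\omega_k$. Recall
that $\Theta$ is locally constant on $O$. Hence every $q\in\Gamma$ close
enough to $p$ has the following properties.
\begin{enumerate}[$-$]
\item For $|s|\leq\ell+2$, the point $\psi_sq$ lies in the part of $R$
where $\lambda=1$ and over which $\delta_{c_1},\dotsc,\delta_{c_m}$
vanish. Also $h(\psi_sq)=\varepsilon s$.
\item For $|k|\leq\ell$, the point $\psi_{\varepsilon k}q$ is
nonsingular and $\Theta(\zeta(\psi_{\varepsilon k}q))=\omega_k$.
\end{enumerate}
Let $\tilde q\in\pi^{-1}(q)$. Comparing the definition of the functions
$\delta_c$ with \eqref{eq:generators}, we obtain
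$$\rho_{\tilde q}(c)(s)=\varepsilon\,\rho_\omega(\bar c)(\varepsilon s)
\qquad\text{for }c\in S\text{ and }|s|\leq\ell+\tfrac12.$$
Under $\rho_\omega$, a word of length at most $\ell$ keeps the point $0$
inside $[-\ell/4,\ell/4]$ at every step. It follows that
$\rho_{\tilde q}(u_j)(0)=\varepsilon\,\rho_\omega(\bar u_j)(0)=0$ for
all $j$. So $\tilde q$ is a barrier.

Let $U\subseteq M$ be the set of points $\psi_sq$, where $|s|<\frac12$
and $q$ ranges over small open neighbourhoods in $\Gamma$ of all the
points $p$ as above. Then $U$ is open. Every orbit in $K$ meets $U$,
because the rotation by $2\alpha$ is minimal. The limit set of any
forward orbit in $M$ contains a full orbit in $K$, by
Lemma~\ref{lem:plug}(2). Hence every forward orbit meets $U$. By
compactness, it does so within a time $T_0$ that does not depend on the
orbit. Every point of $X$ over $U$ is within time $\frac12$ of a
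barrier. This proves the claim, with $T=T_0+1$.

Statement (3) follows from the claim. Since $d\geq2$, statements (1) and
(2) follow from the claim and Proposition~\ref{prop:criterion}. The
elements of $G$ are isotopic to the identity because the generators
are.\qed

\subsection{Remarks}

The relation in Lemma~\ref{lem:uniform} depends on the number of
breakpoints between two barriers. A single common fixed point in each
minimal set would therefore not be enough for our proof. We need
barriers at bounded distances along every orbit, and this is why
$\Theta$ is made locally constant on $O$.

The hypothesis $\chi(M)=0$ provides the flow, and $n\geq3$ provides room
for the plug. We do not know whether (H) holds for the $2$-sphere or the
$2$-torus.

The proof of Lemma~\ref{lem:field} uses that the generators are affine
between their breakpoints. Smoothing the breakpoints destroys this
property, so our construction gives no counterexample to (D). It does
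show that a proof of (D) for any of the manifolds in
Theorem~\ref{theo:main} must use differentiability.

\section{Some consequences}\label{sec:consequences}

\begin{coro}\label{coro:manifolds}
Statement {\rm(H)} fails for every closed connected smooth manifold of
odd dimension at least three, and for the torus of every dimension at
least three. It also fails for the product of any of these manifolds
with any closed manifold.
\end{coro}

\begin{proof}
Closed manifolds of odd dimension and tori have Euler characteristic
zero, so Theorem~\ref{theo:main} applies. On a product, let $G$ act
trivially on the second factor. An invariant probability measure would
project to an invariant probability measure on the first factor.
\end{proof}

An amenable group preserves a probability measure whenever it acts on a
nonempty compact space. So the groups of Theorem~\ref{theo:main} are
nonamenable groups without noncyclic free subgroups. They do contain
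free monoids, and these come from the same displacement of convex
subgroups that gave a relation in Lemma~\ref{lem:field}. We use the
following result of Longobardi, Maj and Rhemtulla
\cite[Lemma~8]{LongobardiMajRhemtulla}, in the form given in
\cite[Lemma~13]{Sanchez}: a group with a two-sided invariant total order
and a convex subgroup that is not normal contains a free monoid on two
generators.

\begin{coro}\label{coro:monoids}
Let $G$ be the group constructed in Section~\ref{sec:generators}. Then
$G$ is torsion free, and every noncommutative subgroup of $G$ contains a
free monoid on two generators.
\end{coro}

\begin{proof}
The flow on $X$ has no periodic orbit. By \eqref{eq:orbit}, each action
$\rho_p$ factors through $G$, and together these actions are faithful.
Hence $G$ is torsion free.

Let $f,g\in G$ be noncommuting elements. There are $p\in X$ and a
component $J$ of the complement in $\R$ of their common fixed points
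under $\rho_p$ such that $f$ and $g$ do not commute on $J$. The barriers
make $J$ bounded. So the group $H$ induced by $\langle f,g\rangle$ on
$J$ consists of piecewise affine maps with finitely many breakpoints.
Declare $e\in H$ positive if its leftmost slope different from $1$ is
greater than $1$. This defines a two-sided invariant total order on $H$.
For each $t\in J$, the subgroup $H_t$ of elements that are the identity
to the left of $t$ is convex.

The commutator $e$ of $f$ and $g$ is nontrivial in $H$. It is the
identity near the left end of $J$, so the infimum $t$ of its support
belongs to $J$. There is $k\in H$ with $k(t)>t$. Then $e$ belongs to
$H_t$ but not to $kH_tk^{-1}=H_{k(t)}$. Thus $H_t$ is not normal, and
$H$ contains a free monoid on two generators. Preimages of these
generators generate a free monoid in $\langle f,g\rangle$.
\end{proof}

\end{document}
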